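\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Algebraic cycles on symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\bC{\mathbf{C}}
\def\bQ{\mathbf{Q}}
\def\bA{\mathbf{A}}
\def\Gm{\mathbf{G}_m}
\def\ad{\mathrm{ad}}
\def\at{\mathrm{at}}
\def\tr{\mathrm{tr}}
\def\ch{\mathrm{ch}}
\def\End{\mathcal{E}nd}
\def\Spec{\mathrm{Spec}\,}
\begin{document}
\maketitle

\begin{center}{\bf Introduction}\end{center}

Let $X$ be a complex symplectic variety in the sense of Beauville [Be].
If $X$ has a projective symplectic resolution, then the cohomology of each
fiber is spanned by algebraic cycles, by a theorem of Kaledin [Ka 2]. The
local intersection cohomology of $X$ is a direct summand of this cohomology.

Many symplectic singularities have no such resolution. By Namikawa [Na], a
conical one has a projective symplectic resolution exactly when it has a
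Poisson smoothing. It is natural to ask whether the local intersection
cohomology is algebraic for the other singularities as well. In degree $2$
this follows from the Lefschetz theorem on $(1,1)$-classes, and for terminal
$X$ this group is the tangent space to the Poisson deformations of [Na].
In higher degrees the question is an instance of the Hodge conjecture.
Kaledin's proof uses a finite resolution of the diagonal by a tilting bundle,
and so depends on smoothness.

We answer the question in all degrees below the codimension of the singular
locus, and hence completely for isolated singularities. Call $X=\Spec R$
{\em conical} if $R=\oplus_{w\ge 0}R_w$, $R_0=\bC$, and the symplectic form
$\omega$ has weight $l>0$.
\vspace{0.2cm}

{\bf Theorem (5.1)}. {\em Let $X=\Spec R$ be a singular conical symplectic
variety with regular locus $U$, and let $c$ be the codimension of
$X\setminus U$. There are finitely generated graded $R$-modules
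$M_1,\dots,M_r$ whose Chern characters, truncated to degrees $<c$, span}
$$\bigoplus_{j<c}H^j(U,\bQ)=\bigoplus_{j<c}IH^j(X,\bQ).$$

Every symplectic singularity is analytically conical by Xu and Zhuang [X-Z],
so the theorem applies to all germs (Corollary (5.2)). The cone over a compact
$3$-Sasakian manifold has at most an isolated symplectic singularity, and we
obtain:
\vspace{0.2cm}

{\bf Corollary (5.3)}. {\em Let $X$ be a conical symplectic variety which is
smooth outside the vertex. Then the rational cohomology of
$(X\setminus 0)/\bC^*$ is spanned by algebraic cycles. In particular, the Hodge
conjecture holds for the twistor space of every compact $3$-Sasakian manifold,
and for all products of such spaces.}
\vspace{0.2cm}

For a non-isolated singularity we do not reach the degrees $j\ge c$. That part
of the question remains open here; see Remark (5.5).

Let us outline the proof. Put $\dim X=2n$. In \S 1 we identify
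$H^{2i}(U,\bC)$, for $2i<c$, with the weight zero part of $H^i(U,\Omega^i)$,
and show that the odd groups vanish in this range. These are standard
Hodge-theoretic arguments; for isolated singularities compare
Galicki--Salamon [G-S] and Tighe [Ti]. The real problem is to construct the
cycles, and we do this modulo a large prime $p$.

Let $\kappa$ be the Deligne--Illusie class of $U$, which obstructs a lifting
of Frobenius, and let $\tau_0$ be the Cartier trace. In \S 2 we show that
every class $\gamma\in H^i(\Omega^i)_0$ has the form
$$\gamma=\tau_0(f\kappa^i)$$
for a {\em function} $f$ of degree $((n-i)p-n)l$. In \S 3 we quantize the three
objects on the right. The function $f$ becomes a section $a$ of an Azumaya
algebra, $\tau_0$ becomes the reduced trace, and $\kappa$ becomes the Atiyah
class. For reasons of weight the formula has no quantum corrections. In \S 4
we write the Azumaya algebra as $\End(E)$ near the vertex. Then $\gamma$ is
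expressed by the classes $\tr(a\cdot\at(E)^j)$, and so by Chern characters of
the generalized eigenbundles of $a$. These bundles lift to characteristic zero.

The method of quantizing modulo $p$, splitting, and lifting is due to
Bezrukavnikov and Kaledin ([B-K 2], [Ka 2]; see also [B-V]). Propositions (3.3)
and (3.4) are versions of their results, proved here in the form that we need.
The new steps are Propositions (2.3), (3.5) and (4.3), which replace the
resolution of the diagonal. They also give a lower bound of McKay type for the
number of simple modules of the quantization (Corollary (5.4)).

\section{Hodge theory of the regular locus}

(1.1) Let $X$, $U$, $c$ be as in Theorem (5.1), and put $\Sigma=X\setminus U$.
The variety $X$ has rational Gorenstein singularities [Be], and $c$ is even
[Ka 1]. Put $m=c/2-1$. A subscript $w$ denotes the part of weight $w$. Fix a
$\bC^*$-equivariant projective log resolution $\pi:\tilde X\to X$ which is an
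isomorphism over $U$, and let $\Delta=\pi^{-1}(\Sigma)_{red}$. The form
$\omega$ extends to $\tilde X$.

As $X$ is Cohen--Macaulay, $H^b(U,\cO)=0$ for $0<b\le c-2$. Let $\mathcal F$ be
a vector bundle on $U$, and let $P_\bullet$ be a resolution by finite free
$R$-modules of a module extending $\mathcal F^\vee$. Then $P_\bullet^\vee$
resolves $\mathcal F$ on $U$, and therefore
\begin{equation}
H^b(U,\mathcal F)=H^b(P_\bullet^\vee)\qquad (b\le c-2).
\end{equation}
In particular these groups are finite $R$-modules.
\vspace{0.2cm}

{\bf Lemma (1.2)}. {\em The natural map
$\mathrm{gr}_F^aH^{a+b}(U,\bC)\to H^b(U,\Omega^a)_0$ is injective for
$a+b\le c-1$. For $a+b\le c-2$ it is bijective, and $H^b(U,\Omega^a)_w=0$ for
all $w<0$.}
\vspace{0.2cm}

{\em Proof} (cf. [Ar]). The Grothendieck dual of
$K^a=R\pi_*\Omega^a_{\tilde X}(\log\Delta)$ is
$R\pi_*\Omega^{2n-a}_{\tilde X}(\log\Delta)(-\Delta)[2n]$. At a point $y$ of
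codimension $d$, the group $H^b_y(K^a)$ is thus Matlis dual to the stalk of
$R^{d-b}\pi_*\Omega^{2n-a}(\log\Delta)(-\Delta)$. By Steenbrink [St], this sheaf
vanishes when $(d-b)+(2n-a)>2n$, that is, when $a+b<d$. Hence
$H^b(X,K^a)\to H^b(U,\Omega^a)$ is injective for $a+b\le c-1$ and bijective
for $a+b\le c-2$.

The complex $K^a$ is independent of the log resolution, and can also be
computed on an orbifold one. Take a log resolution $\mathcal T$ of the stack
$[(X\setminus 0)/\bC^*]$ which is an isomorphism over $[U/\bC^*]$. Let $L$ be
the tautological line bundle on $\mathcal T$. Then
$\Spec_{\mathcal T}\oplus_{w\ge0}L^w$ is proper over $X$ and contains $U$ as
the complement of a normal crossing divisor. Its sheaf of logarithmic
$a$-forms is the pull-back of a bundle $Q^a$ on $\mathcal T$. So
$$H^b(X,K^a)=\bigoplus_{w\ge0}H^b(\mathcal T,Q^a\otimes L^w).$$
Adding the section at infinity gives a $\mathbf P^1$-bundle which compactifies
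$U$, and its logarithmic $a$-forms are again pulled back from $Q^a$. Hence the
summand $w=0$ is $\mathrm{gr}_F^aH^{a+b}(U,\bC)$. Q.E.D.
\vspace{0.2cm}

{\bf Proposition (1.3)}. {\em (1) For $j<c$, the group $H^j(U,\bQ)$ vanishes if
$j$ is odd, and is of type $(j/2,j/2)$ if $j$ is even. If $c\ge4$, then
$H^2(U,\bQ)$ is spanned by first Chern classes.}

{\em (2) For $i\le m$ we have $H^{2i}(U,\bC)=H^i(U,\Omega^i)_0$. Every element
of this group comes from $H^i(\tilde X,\Omega^i)$, and lies in
$H^i(U,\Omega^i_{prim})$. Here $\Omega^i_{prim}\subset\Omega^i$ is the direct
summand killed by contraction with $\omega^{-1}$.}
\vspace{0.2cm}

{\em Proof}. For $j<c$ the group $H^j(U)=IH^j(X)$ is a quotient of
$H^j(\tilde X)$. The latter is pure of weight $j$, since $\tilde X$ is smooth
and retracts to the projective fiber $\pi^{-1}(0)$. Therefore $H^j(U)$ is a
quotient of $H^j(\bar X)$ for a smooth projective $\bar X\supset\tilde X$. In
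particular, a class $\gamma$ of type $(a,b)$ comes from
$H^b(\tilde X,\Omega^a)$.

Suppose that $a<b$. The class
$\gamma\omega^{n-a}\in H^b(\tilde X,\Omega^{2n-a})$ has total degree $>2n$. By
Saito's decomposition theorem [Sa], $R\pi_*\Omega^{2n-a}_{\tilde X}[a]$ is the
direct sum of a complex supported on $\Sigma$ and a graded piece of the
de Rham complex of $IC_X$. The second summand lies in degrees $\le0$, and $X$
is affine. So $\gamma\omega^{n-a}$ belongs to the first summand, and restricts
to zero on $U$. But $\omega^{n-a}:\Omega^a_U\to\Omega^{2n-a}_U$ is an
isomorphism, so $\gamma=0$ by (1.2). Hodge symmetry and the Lefschetz theorem
on $\bar X$ now give (1).

In (2), only the last assertion remains. The contraction of $\gamma$ with
$\omega^{-1}$ lies in $H^i(U,\Omega^{i-2})_{-l}$, which is zero. Q.E.D.
\vspace{0.2cm}

This proves Theorem (5.1) when $c\le4$, since line bundles on $U$ can be
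linearized. {\em In \S\S 2--4 we assume that $c\ge6$.}

\section{Higher Cartier operators}

(2.1) {\bf Reduction modulo $p$}

Choose a subring $S\subset\bC$, smooth and of finite type over $\mathbf Z$,
over which our data are defined. We enlarge $S$ finitely many times in what
follows. We assume that $(2n)!\,l$ is invertible in $S$, that $R_S$ is
$S$-free with normal Cohen--Macaulay geometric fibers, and that $\Sigma_S$ has
codimension $c$ in each fiber. Then (1) holds after base change. By generic
freeness we may assume that the modules $H^b(U_S,\Omega^a)$, $b\le c-2$, are
free in each weight and commute with base change. We also spread out the
classes and the line bundles of (1.3).

Take a closed point of $\Spec S$, and let $k$ be an algebraic closure of its
residue field, of characteristic $p$. Lift $S\to k$ to an injection
$S\to W=W(k)$, by sending \'etale coordinates to algebraically independent
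lifts. From now on $X$, $R$, $U$, $\tilde X$ denote the reductions over $k$,
unless a base ring is indicated.

Put $Z=R^p$ and $X'=\Spec Z$. A prime denotes the Frobenius twist, and
$F:U\to U'$ is the relative Frobenius. We grade $Z$ as a subring of $R$, so
that $\omega'$ has weight $pl$. Then:

\begin{enumerate}
\item[(a)] $H^b(U',\cO)=0$ for $1\le b\le4$.
\item[(b)] $H^0(U',\Omega^1)$ and $H^0(U',\Omega^2)$ have only positive weights.
\item[(c)] For $i\le m$, $H^i(U',\Omega^i)$ is a finite $Z$-module without
negative weights. Its weight zero part $\mathsf H^i$ consists of primitive
classes coming from $\tilde X'$.
\item[(d)] $\mathsf H^1$ has a basis of first Chern classes.
\end{enumerate}

{\bf Lemma (2.2)}. {\em After enlarging $S$, every element in the image of
$H^{2n}_{dR}(\tilde X/k)\to H^{2n}_{dR}(U/k)$ is the class of $f\omega^n$ for
some $f\in R$.}
\vspace{0.2cm}

{\em Proof}. Embed $X_S$ in an affine space $V$ over $S$, and let $\mathcal W$
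be the Weyl algebra of $V$. Consider the direct image of right
$\mathcal W$-modules
$$K=R\Gamma(\tilde X_S,\Omega^\bullet_{\tilde X_S/S}\otimes_{\cO_V}\mathcal W)[2n],$$
and the analogous complex $K_U$ for $U_S$. Both commute with base change.
Applying $-\otimes^L_{\mathcal W}\cO_V$ gives the de Rham cohomology of
$\tilde X_S$ and of $U_S$, shifted by $2n$. The complex $K$ is perfect, because
$\tilde X_S\to V$ is proper and $\mathcal W$ is noetherian of finite global
dimension. The section $\omega^n\otimes1$ defines a morphism
$e:\mathcal W\to K$.

Over $\bC$, the complex $K$ is the direct sum of the simple module $I=IC_X$ and
a complex supported on $\Sigma$. The latter has no nonzero morphism to $K_U$.
Hence the restriction map factors as $K\to I\to K_U$. The composite of $e$ with
$K\to I$ is nonzero, and so it is surjective. After enlarging $S$, the module
$I$, this factorization and this surjectivity are all defined over $S$.

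Now tensor with $k$ and with $\cO_V$, and take $H^0$. The map of the lemma
factors through $I\otimes_{\mathcal W}\cO_{V}\otimes_Sk$, which is a quotient of
$\cO_V\otimes_Sk$. A function $f$ is sent to the class of $f\omega^n$. Q.E.D.
\vspace{0.2cm}

Let $C$ be the Cartier operator, and define
$$\tau_0:F_*\cO_U\to\cO_{U'},\qquad \tau_0(f)=C(f\omega^n)/\omega'^n.$$
This map has weight $-nl(p-1)$, and the pairing $\tau_0(fg)$ is perfect.

Let $\kappa\in H^1(U',F_*\cO_U\otimes T_{U'})$ be the obstruction to lifting
$F$ to the given model of $U$ over $W_2=W/p^2$. It has weight zero, because the
model is equivariant. Using $\omega'$, we regard $\kappa$ as a class of weight
$pl$ in $H^1(U',F_*\cO_U\otimes\Omega^1_{U'})$.
\vspace{0.2cm}

{\bf Proposition (2.3)}. {\em For $i\le m$ and $\gamma\in\mathsf H^i$, there is
$f\in R$, homogeneous of degree $((n-i)p-n)l$, such that
$\tau_0(f\kappa^i)=\gamma$.}
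\vspace{0.2cm}

{\em Proof}. Let $Y$ be $\tilde X$ or $U$. Deligne and Illusie [D-I] construct
morphisms $\varphi^i:\Omega^i_{Y'}[-i]\to F_*\Omega^\bullet_Y$ which induce
$C^{-1}$ on cohomology sheaves. Here $\varphi^i$ is the antisymmetrized $i$-th
power of $\varphi^1$. The composite of $\varphi^1$ with the projection to
$F_*\cO_Y$ is the obstruction class $\kappa_Y$. Pair with $\varphi^i$ by means of
$$F_*\Omega^\bullet_Y\otimes F_*\Omega^\bullet_Y\stackrel{\wedge}{\to}
F_*\Omega^\bullet_Y\stackrel{C}{\to}\Omega^{2n}_{Y'}[-2n].$$
This gives a morphism
$$\psi_i:F_*\Omega^\bullet_Y\to
\wedge^iT_{Y'}\otimes\Omega^{2n}_{Y'}[i-2n]=\Omega^{2n-i}_{Y'}[i-2n],$$
which is an isomorphism on the cohomology sheaf of degree $2n-i$. Thus
$\oplus_i\psi_i$ is a quasi-isomorphism, and
$\psi_i:H^{2n}_{dR}(Y)\to H^i(Y',\Omega^{2n-i})$ is surjective. These maps
commute with restriction from $\tilde X$ to $U$. Multiplication by a form
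$\beta$ of top degree factors through the projection to $F_*\cO_Y$, so
$\psi_i([\beta])=\pm C(\beta\kappa_Y^i)/i!$.

By (c), $\gamma\omega'^{n-i}$ comes from $\tilde X'$. By (2.2), it therefore
equals $\psi_i([f\omega^n])$ on $U'$ for some $f\in R$. The composite
$$\Omega^i_{U'}\stackrel{\omega'^{n-i}}{\longrightarrow}\Omega^{2n-i}_{U'}
=\wedge^iT_{U'}\otimes\Omega^{2n}_{U'}\cong\Omega^i_{U'}$$
is a nonzero scalar on $\Omega^i_{prim}$, since $p>2n$. So $\tau_0(f\kappa^i)$
is a nonzero multiple of $\gamma$. It remains to rescale $f$ and to take its
homogeneous part of the stated degree. Q.E.D.

\section{The canonical quantization modulo $p$}

(3.1) Over $\bC$ we have $H^1(U,\cO)=H^2(U,\cO)=0$. So the quantizations of $U$
are classified by their periods, and the one with period zero is graded and
even ([B-K 1], [Lo, \S 2], [B-P-W, \S 3]). Its $\bC^*$-finite global sections
form a non-negatively graded algebra $A$ with the following properties:

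\begin{enumerate}
\item[(i)] $A$ is free over $\bC[\hbar]$, where $\deg\hbar=l$, and $A/\hbar A=R$.
\item[(ii)] The commutator divided by $\hbar$ induces the Poisson bracket of $R$.
\item[(iii)] $A$ has a graded anti-involution $\sigma$ with
$\sigma(\hbar)=-\hbar$, inducing the identity on $R$.
\end{enumerate}

Choose homogeneous generators $x_1,\dots,x_N$ of $R_S$, of degrees
$d_1,\dots,d_N$, and homogeneous lifts $\tilde x_i\in A$. Let $A_S$ be the
$S[\hbar]$-subalgebra generated by these lifts. After enlarging $S$, it is
$\sigma$-stable, and the commutators of the $\tilde x_i$ and lifts of the
defining relations of $R_S$ lie in $\hbar A_S$. Then $A_S/\hbar A_S=R_S$, and
$A_S$ is free over $S[\hbar]$. We now write $A=A_S\otimes_S k$.
\vspace{0.2cm}

(3.2) {\bf Derivations}

Put $H_f=\{f,\cdot\}$. We have $\omega=d\alpha$, where $l\alpha$ is the
contraction of $\omega$ with the Euler field. So $L_{H_f}\alpha$ is exact. Then
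$L_{H_f^p}\alpha=(L_{H_f})^p\alpha$ is exact, and hence $H_f^p=H_g$ for some
$g\in R$.

Choose a homogeneous $g_i\in A$ lifting such a $g$ for $f=x_i$. Call
$z_i\in A$ a {\em good lift} of $x_i^p$ if it is homogeneous of degree $pd_i$ and
$$z_i\equiv\tilde x_i^p-\hbar^{p-1}g_i \pmod{\hbar^p}.$$
Since $\ad(\tilde x_i^p)=\ad(\tilde x_i)^p$, a good lift satisfies
$[z_i,A]\subset\hbar^{p+1}A$.

A $k[\hbar]$-linear derivation $D$ of $A$ reduces to a Poisson vector field on
$U$. This field has the form $f\mapsto\eta_D(H_f)$ for a closed $1$-form
$\eta_D$. For $D=\ad(b)/\hbar$ we have $\eta_D=-d\bar b$, where $\bar b$ is $b$
modulo $\hbar$.

Recall the identity $D(b^p)=\ad(b)^{p-1}(Db)$, and Cartier's formula
$\langle C\eta,\xi'\rangle=\eta(\xi^p)-\xi^{p-1}(\eta(\xi))$. For a good lift
they give
\begin{equation}
D(z_i)\equiv\hbar^{p-1}\xi_D(x_i^p)\pmod{\hbar^p},
\end{equation}
where $\xi_D$ is the vector field on $U'$ defined by
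$\xi_D(f^p)=-\langle C\eta_D,H'_f\rangle$. Up to sign, $\xi_D$ corresponds to
$C\eta_D$ under $\omega'$.

We shall use the following remark twice.
\vspace{0.15cm}

$(*)$ {\em Let $e\ge2pl$, and let $\xi_i$ be vector fields on $U'$ of weight
$pd_i-e$, for $1\le i\le N$. If the matrix $(\xi_i(x_j^p))$ is skew-symmetric,
then all the $\xi_i$ vanish.}
\vspace{0.15cm}

Indeed, by skew-symmetry the matrix defines a bivector on $U'$ of weight $-e$.
It corresponds to a $2$-form of weight $2pl-e\le0$, which is zero by (b).
\vspace{0.2cm}

{\bf Proposition (3.3)}. {\em The center of $A$ is isomorphic to $Z[\hbar]$ as a
graded $k[\hbar]$-algebra, in such a way that each $x_i^p$ corresponds to a
good lift.}
\vspace{0.2cm}

{\em Proof}. Suppose that we have good lifts with $[z_i,A]\subset\hbar^rA$ for
all $i$, where $r\ge p+1$. Put $D_i=\ad(z_i)/\hbar^r$. By (2),
$$[z_i,z_j]\equiv\hbar^{r+p-1}\xi_{D_i}(x_j^p)\pmod{\hbar^{r+p}}.$$
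So $(*)$ applies with $e=(r+p-1)l$, and gives $C\eta_{D_i}=0$. Thus
$\eta_{D_i}$ is locally exact. It is exact by (a), say $\eta_{D_i}=-d\bar b_i$
with $b_i\in A$ homogeneous. Replacing $z_i$ by $z_i-\hbar^{r-1}b_i$ increases
$r$ by one. For large $r$, the commutators $[z_i,\tilde x_j]$ vanish for reasons
of degree. We have found central good lifts.

Let $\mathcal Z$ be the center. Then $\mathcal Z/\hbar\mathcal Z$ contains the
$x_i^p$ and lies in the Poisson center $R^p$ of $R$. So it equals $Z$.

The group scheme $\mu_2\times\mu_p$ acts on $\mathcal Z$ through $\sigma$ and
the grading. It acts trivially on $Z$ and faithfully on $\hbar$. Therefore
$\mathcal Z=\mathcal Z_0\otimes_{k[\hbar^{2p}]}k[\hbar]$, where the invariant
ring $\mathcal Z_0$ is a flat graded deformation of $Z$ over $k[\hbar^{2p}]$.
The successive obstructions to its triviality lie in
$T^1_Z\subset H^1(U',T_{U'})$, in weights $\le-2pl$. By (c), this group has no
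weight below $-pl$. Hence $\mathcal Z\cong Z[\hbar]$.

The element corresponding to $x_i^p$ differs from $z_i$ by an element of
$\hbar Z[\hbar]$ whose degree is divisible by $p$. Such an element is divisible
by $\hbar^p$. Q.E.D.
\vspace{0.2cm}

We identify the center with $Z[\hbar]$. Since $A/\hbar A=R$, the algebra $A$ is
a maximal Cohen--Macaulay $Z[\hbar]$-module. So it defines a locally free sheaf
of algebras $\cA$ of rank $p^{2n}$ on $U'\times\bA^1$, with
$\cA|_{\hbar=0}=F_*\cO_U$.
\vspace{0.2cm}

{\bf Proposition (3.4)}. {\em The algebra $\cA$ is Azumaya where $\hbar\ne0$.
There is a homogeneous $Z[\hbar]$-linear map $\tau:A\to Z[\hbar]$ which equals
$\tau_0$ at $\hbar=0$, and is a nonzero constant multiple of the reduced trace
at $\hbar=1$.}
\vspace{0.2cm}

{\em Proof}. Pull $\cA$ back by an arc $\Spec k[[t]]\to U'\times\bA^1$ which
starts on $U'\times0$ and is not contained in it. Take an ideal of the generic
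fiber and intersect it with the lattice over $k[[t]]$. The intersection is
saturated, and so it is stable under the operators $\ad(b)/\hbar$. Its
reduction is an ideal of
$k[y_1,\dots,y_{2n}]/(y_1^p,\dots,y_{2n}^p)$ which is stable under all
$\partial/\partial y_j$, and hence is zero or everything. In the same way the
center has rank one. So the generic fiber is central simple.

The non-Azumaya locus is the zero locus of the determinant of
$\cA\otimes\cA^{op}\to\End(\cA)$, and it is $\Gm$-stable. Suppose that it has a
component other than $U'\times0$. The closure of this component contains the
vertex of $X'\times\bA^1$, and so meets $\{\hbar=0\}$ in dimension $\ge2n-1$.
Hence it meets $U'\times0$. It then contains an arc as above, a contradiction.

Let $\tau$ be the reduced trace divided by the largest possible power of
$\hbar$. Its reduction $\bar\tau$ is nonzero and kills Poisson brackets. The
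forms $\{f,g\}\omega^n$ generate $d\Omega^{2n-1}_U$ over $\cO_{U'}$, so
$\bar\tau=u\tau_0$ with $0\ne u\in Z$. The discriminant of the pairing
$\tau(ab)$ does not vanish where $\hbar\ne0$, nor at the generic point of
$U'\times0$. So it vanishes nowhere. Hence $u$ is a nonzero constant, and we
divide $\tau$ by $u$. Q.E.D.
\vspace{0.2cm}

Put $A_1=A/(\hbar-1)$ and $\cA_1=\cA|_{\hbar=1}$. The derivations of the Azumaya
algebra $\cA_1$ form an extension of $T_{U'}$ by $\cA_1/\cO$. We call its class
in $H^1(U',(\cA_1/\cO)\otimes\Omega^1)$ the {\em Atiyah class} of $\cA_1$.
\vspace{0.2cm}

{\bf Proposition (3.5)}. {\em There is a class
$\kappa_\hbar\in H^1(U'\times\bA^1,\cA\otimes\Omega^1_{U'})$ of weight $pl$ whose
value at $\hbar=0$ is $\pm\kappa$, and whose value $\kappa_1$ at $\hbar=1$ lifts
the Atiyah class of $\cA_1$.}
\vspace{0.2cm}

{\em Proof}. We use the model over $W_2$, as in [BK-K]. Lift the central element
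$x_i^p$ to a homogeneous element $\tilde z_i\in A_{W_2}$ which is congruent to
$\tilde x_i^p$ modulo $\hbar$. Then
$$D_i=\ad(\tilde z_i)/p\hbar$$
is a derivation of $A$ of degree $pd_i-l$, and $\eta_{D_i}=-x_i^{p-1}dx_i$. Hence
the fields $\xi_{D_i}$ generate $T_{U'}$.

A derivation preserves the center. For reasons of degree,
$D_i|_Z=\hbar^{p-1}\sum_{s\ge0}\hbar^{ps}\xi_{i,s}$, where $\xi_{i,s}$ is a
vector field of weight $pd_i-(s+1)pl$. The matrix
$D_i(x_j^p)=[\tilde z_i,\tilde z_j]/p\hbar$ is skew-symmetric, so the terms with
$s\ge1$ vanish by $(*)$. By (2) we get $D_i|_Z=\hbar^{p-1}\xi_{D_i}$.

Let $\mathcal D$ be the sheaf of derivations of $\cA$ generated, over the center,
by the $D_i$ and by all $\ad(b)/\hbar$. We claim that the sequence
\begin{equation}
0\to\cA/\cO\stackrel{\ad/\hbar}{\longrightarrow}\mathcal D
\longrightarrow T_{U'}[\hbar]\to0
\end{equation}
is exact, where the last map is $D\mapsto\hbar^{1-p}D|_Z$. We have just proved
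surjectivity. The map $\ad/\hbar:\cA/\cO\to\End(\cA)$ is injective on every
fiber, including those over $\hbar=0$, so its image is a subbundle. Where
$\hbar\ne0$, this image contains all $\cO$-linear derivations, since $\cA$ is
Azumaya there. It therefore contains them everywhere. This proves the claim.

The class $\epsilon$ of (3) has weight $pl$, and at $\hbar=1$ it is the Atiyah
class. At $\hbar=0$, the map $D\mapsto\eta_D$ identifies (3), up to signs, with
the Cartier sequence
$$0\to F_*\cO_U/\cO_{U'}\stackrel{d}{\to}F_*\Omega^1_{U,closed}
\stackrel{C}{\to}\Omega^1_{U'}\to0.$$
Local liftings of Frobenius split this sequence. Two such splittings differ by
$d$ applied to the cocycle which defines $\kappa$ [D-I, \S 2]. So
$\epsilon|_{\hbar=0}$ is the image of $\pm\kappa$.

By (2.3) with $i=0$, there is a homogeneous $b_0\in A$ with $\tau(b_0)=1$. The
map $a\mapsto\tau(ab_0)$ is a graded splitting of $\cO\to\cA$. Hence $\epsilon$
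has a homogeneous lift to $\cA\otimes\Omega^1$. At $\hbar=0$ this lift differs
from $\pm\kappa$ by a class in $H^1(U',\Omega^1)_{pl}$. Subtracting the
pull-back of that class, we obtain $\kappa_\hbar$. Q.E.D.

\section{The splitting bundle}

Let $\hat Z$ be the completion of $Z$ at the vertex, and let
$\hat U\subset\Spec\hat Z$ be the inverse image of $U'$. It is regular and
$F$-finite, and $\Omega^1_{\hat U}$ is the pull-back of $\Omega^1_{U'}$. For a
graded coherent sheaf $\mathcal F$ we have
$H^b(\hat U,\mathcal F)=H^b(U',\mathcal F)\otimes_Z\hat Z$. If
$H^b(U',\mathcal F)$ is finite over $Z$, this is the product of its weight spaces.
\vspace{0.2cm}

{\bf Lemma (4.1)}. {\em There is a vector bundle $E$ on $\hat U$ with
$\cA_1|_{\hat U}\cong\End(E)$. It satisfies $H^b(\hat U,\End(E))=0$ for $b=1,2$.}
\vspace{0.2cm}

{\em Proof}. The Brauer class of $\cA_1$ is killed by $p^n$. So it suffices to
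show that $H^2_{et}(\hat U,\Gm)$ has no $p$-torsion. Put $\nu=\Gm/\Gm^p$. We
have to show that the injection
$\mathrm{Pic}(\hat U)/p\to H^1_{et}(\hat U,\nu)$ is onto. We use the exact
sequence of \'etale sheaves (cf. [Sh])
$$0\to\nu\stackrel{d\log}{\longrightarrow}\Omega^1_{closed}
\stackrel{1-C}{\longrightarrow}\Omega^1\to0.$$
By (a), the sheaf $d\cO$ has vanishing $H^1$ and $H^2$. So
$C:H^b(\Omega^1_{closed})\to H^b(\Omega^1)$ is surjective for $b=0$ and
bijective for $b=1$. As a semilinear operator on forms on $\hat U$, it divides
weights by $p$.

Let $\eta_0\in H^0(\Omega^1)$ be homogeneous. Choose homogeneous closed forms
$\eta_s$ with $C\eta_s=\eta_{s-1}$ for $s\ge1$. Their weights tend to infinity
by (b), and $(1-C)(-\sum_{s\ge1}\eta_s)=\eta_0$. It follows that $1-C$ is
surjective on $H^0$.

Therefore $H^1(\nu)$ is the fixed space of a $p$-linear operator on
$H^1(\hat U,\Omega^1)$ which multiplies weights by $p$. By (c), the fixed
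vectors lie in $\mathsf H^1$. So
$\dim_{\mathbf F_p}H^1(\nu)\le\dim_k\mathsf H^1$. By (d),
$\mathrm{Pic}(\hat U)/p$ has at least this dimension. This proves the first
assertion. The second holds because $A_1$ is a maximal Cohen--Macaulay
$Z$-module. Q.E.D.
\vspace{0.2cm}

{\bf Lemma (4.2)}. {\em The bundle $E$ is the pull-back of a $\Gm$-equivariant
bundle on $U'$.}
\vspace{0.2cm}

{\em Proof}. We follow Vologodsky's argument in [Ka 2, Appendix]. The module
$M=\Gamma(\hat U,E)$ is reflexive, so
$\mathrm{Ext}^1_{\hat Z}(M,M)\subset H^1(\hat U,\End(E))=0$.

For $r\ge1$, let $G_r$ be the algebraic group of pairs $(t,\phi)$, where
$t\in\Gm$ and $\phi$ is a $t$-semilinear automorphism of $M/Z_{\ge r}M$. The
kernel of $G_r\to\Gm$ is the unit group of an algebra, and so is connected. By
rigidity, the family $t^*M$ is trivial over $k[[t-1]]$. Hence $G_r\to\Gm$ is
surjective.

Replace $G_r$ by the image of $G_s$ for $s\gg r$. Both properties persist, and
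the transition maps become surjective with unipotent kernels. A maximal torus of
$G_1$ maps onto $\Gm$ with connected kernel. So $G_1\to\Gm$ has a homomorphic
section, and it lifts successively to all the $G_r$. This makes $M$ the
completion of a graded $Z$-module. That module is locally free on $U'$, because
its non-free locus is a cone. Q.E.D.
\vspace{0.2cm}

We write $E$ also for this equivariant bundle. Let $E_1,\dots,E_r$ be its
indecomposable graded summands, up to isomorphism and shift. Put
$\mathsf H=\oplus_{i\le m}\mathsf H^i$, and regard it as a ring truncated above
degree $m$. Let $\at(E_j)$ be the class of the Atiyah extension of $E_j$, and put
$\ch(E_j)=\tr\exp(\at(E_j))\in\mathsf H$. This makes sense since $m<p$. Signs
and powers of $2\pi\sqrt{-1}$ in the definition of $\ch$ play no role below.
\vspace{0.2cm}

{\bf Proposition (4.3)}. {\em The classes $\ch(E_1),\dots,\ch(E_r)$ span
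$\mathsf H$ over $k$.}
\vspace{0.2cm}

{\em Proof}. For $a\in A_1$, let $\chi(a)\in\mathsf H$ be the weight zero part of
$$\sum_{j\le m}\tau(a\kappa_1^j)/j!\ \in\ \bigoplus_{j\le m}H^j(U',\Omega^j).$$
We compute $\chi$ in two ways.

(i) Let $\gamma\in\mathsf H^i$, choose $f$ as in (2.3), and lift it to a
homogeneous element $a\in A$. The class
$$\tau(a\kappa_\hbar^j)\in H^j(U',\Omega^j)\otimes k[\hbar]$$
is homogeneous of weight $(j-i)pl$. By (c), it is zero for $j<i$, and it is
independent of $\hbar$ for $j=i$. In the latter case its value at $\hbar=0$ is
$\pm\gamma$. Thus $\chi(a)=\pm\gamma/i!$ modulo classes of degree $>i$. It
follows that $\chi:A_1\to\mathsf H$ is surjective.

(ii) The derivations of $\End(E)$ are the Atiyah algebra of $E$ modulo scalars.
So on $\hat U$ we have $\kappa_1=\at(E)+\lambda$ for some
$\lambda\in H^1(\hat U,\Omega^1)$. Regard $a\in A_1$ as an endomorphism of $E$
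over $\hat U$. Let $a_0$ and $\lambda_0$ be the weight zero parts of $a$ and
$\lambda$. The class $\at(E)$ has weight zero, and the groups $H^j(\Omega^j)$
have no negative weights. Hence, up to the constant in (3.4),
$$\chi(a)=\exp(\lambda_0)\cdot\tr\bigl(a_0\exp(\at(E))\bigr).$$

The graded endomorphisms of $E$ of degree zero form a finite dimensional
algebra. So $E$ is the direct sum of the generalized eigenbundles $E(\mu)$ of
$a_0$, $\mu\in k$. For a coherent sheaf $\mathcal F$ on the smooth variety $U'$
with an endomorphism $\phi$, the class $\tr(\phi\cdot\at(\mathcal F)^j)$ is
additive in exact sequences of such pairs (cf. [Il, Chapter V]). It therefore
vanishes when $\phi$ is nilpotent, as one sees by filtering $\mathcal F$ by the
kernels of the powers of $\phi$. Consequently
$$\chi(a)=\exp(\lambda_0)\sum_\mu\mu\cdot\ch(E(\mu)).$$
Since $\exp(\lambda_0)$ is a unit of $\mathsf H$ which does not depend on $a$,
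the assertion follows from (i). Q.E.D.
\vspace{0.2cm}

Let $Z_W$ and $U'_W$ be the base changes of $R_S$ and $U_S$ along the composite
of $S\to W$ with the Frobenius of $W$. They lift $Z$ and $U'$. We multiply their
weights by $p$, as before.
\vspace{0.2cm}

{\bf Lemma (4.4)}. {\em For each $j$ there is a finite graded $Z_W$-module
$N_j$, flat over $W$, whose restriction to $U'$ is $E_j$.}
\vspace{0.2cm}

{\em Proof}. Put $\mathcal E=E_j$. By (4.1), $H^2(U',\End(\mathcal E))=0$. So
$\mathcal E$ has compatible equivariant lifts $\mathcal E_s$ over $W/p^s$. For
$b=0,1$ put
$$N^b=\bigoplus_w\varprojlim_sH^b(U',\mathcal E_s)_w.$$
By (1), the modules $H^b(U',\mathcal E)$ are finite over $Z$. So the terms of
these inverse systems have finite length, and we get an exact sequence
$$0\to N^0\stackrel{p}{\to}N^0\to H^0(U',\mathcal E)\to
N^1\stackrel{p}{\to}N^1\to H^1(U',\mathcal E).$$
By Nakayama's lemma in each weight, $N^0$ and $N^1$ are finite over $Z_W$. The
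module $H^1(U',\mathcal E)$ is supported outside $U'$. So $N^1/pN^1$, and then
$N^1$, vanishes at every point of $U'$. We can take $N_j=N^0$. Q.E.D.

\section{Main Results}

{\bf Theorem (5.1)}. {\em Let $X=\Spec R$ be a singular conical symplectic
variety over $\bC$ with regular locus $U$, and let $c$ be the codimension of
$X\setminus U$. There are finitely generated graded $R$-modules
$M_1,\dots,M_r$ whose Chern characters, truncated to degrees $<c$, span
$\oplus_{j<c}H^j(U,\bQ)$. In particular, the cycle map
$CH^i(U)_{\bQ}\to H^{2i}(U,\bQ)$ is surjective for $2i<c$.}
\vspace{0.2cm}

{\em Proof}. By (1.3) we may assume that $c\ge6$. The modules $N_j$ of (4.4)
define perfect complexes on the regular scheme $U'_W$. Their Chern characters
lie in the finite free $W$-module
$$\mathsf H_W=\bigoplus_{i\le m}H^i(U'_W,\Omega^i_{U'_W/W})_0,$$
and reduce to the classes $\ch(E_j)$ in $\mathsf H_W/p=\mathsf H$. By (4.3) and
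Nakayama's lemma, they generate $\mathsf H_W$.

The map $S\to W$ defining $Z_W$ is injective, and $W$ has the cardinality of
$\bC$. So there is an embedding $W\to\bC$ extending the inclusion of $S$. Put
$M_j=N_j\otimes_W\bC$. The part of $M_j$ in a given residue class of weights
modulo $p$ is a graded $R$-module, after a shift and division of the weights by
$p$. So $M_j$ is a graded $R$-module.

The Chern characters of the $M_j$ span $\oplus_{i\le m}H^i(U,\Omega^i)_0$. By
(1.3) this space is $\oplus_{j<c}H^j(U,\bC)$, and the identification respects
Chern characters. Since these classes are rational, they span over $\bQ$. Q.E.D.
\vspace{0.2cm}

{\bf Corollary (5.2)}. {\em Let $x$ be a singular point of an arbitrary
symplectic variety $X$, and let $c$ be the codimension of the singular locus at
$x$. For $j<c$, identify the local intersection cohomology $IH^j_x(X,\bQ)$ with
the cohomology of the regular part of a small neighborhood of $x$. This group
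vanishes for odd $j$, and is spanned by analytic cycles for even $j$. If $x$ is
an isolated singularity, then all the even rational cohomology of its link is
spanned by such cycles.}
\vspace{0.2cm}

{\em Proof}. By [X-Z, Theorem 1.2], every symplectic singularity is formally
isomorphic to the vertex of a conical one. By Artin approximation the analytic
germs are isomorphic, so (5.1) applies. In the isolated case $c=2n$, and the
link is a closed oriented manifold of dimension $4n-1$. By Poincar\'e duality
it has no even cohomology in degrees $\ge2n$. Q.E.D.
\vspace{0.2cm}

{\bf Corollary (5.3)}. {\em Let $X$ be a conical symplectic variety which is
smooth outside the vertex. Then the rational cohomology of
$T=(X\setminus 0)/\bC^*$ is spanned by algebraic cycles. In particular, the
Hodge conjecture holds for the twistor space of every compact $3$-Sasakian
manifold, and for all products of such spaces.}
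\vspace{0.2cm}

{\em Proof}. If $X$ is smooth, then $T$ is a weighted projective space. Assume
that $X$ is singular. Then $T$ is a projective V-manifold of dimension $2n-1$,
with a tautological ample class $h$. The Gysin sequence and the hard Lefschetz
theorem give
$$H^j(U,\bQ)=H^j(T,\bQ)/h\cdot H^{j-2}(T,\bQ)\qquad(j\le2n-1).$$
The modules $M_j$ are graded, so their Chern characters come from rational
algebraic cycles on $T$. By induction, $H^j(T,\bQ)$ is spanned by algebraic
cycles for $j\le2n-1$. The hard Lefschetz theorem gives the other degrees.

The cone over a compact $3$-Sasakian manifold, with its vertex added, is a
conical symplectic variety which is smooth outside the vertex, and $T$ is the
twistor space [B-G]. The assertion on products follows from the K\"unneth
formula. Q.E.D.
\vspace{0.2cm}

{\bf Corollary (5.4)}. {\em Assume that $c\ge6$, and let $A_1$ be a reduction of
the canonical quantization of $X$ as in \S 3. Then $A_1$ has at least
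$\sum_{j<c}\dim IH^j(X)$ non-isomorphic simple modules whose central character
is the vertex of $X'$.}
\vspace{0.2cm}

{\em Proof}. These are the simple modules of
$A_1\otimes_Z\hat Z=\mathrm{End}(E|_{\hat U})$. They correspond to the
isomorphism classes of indecomposable summands of $E|_{\hat U}$. By (4.3), there
are at least $\dim\mathsf H$ such classes. Q.E.D.
\vspace{0.2cm}

{\bf Remark (5.5)}. The quantization exists on $U$, but it does not extend to
$\tilde X$. So the identity used in (4.3) is proved only in the coherent
cohomology group $H^i(U',\Omega^i)$. For $2i\ge c$, Lemma (1.2) no longer
guarantees that this group detects topological classes. This is why our proof
stops at the degree $c$ when the singularity is not isolated.

\end{document}
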